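\documentclass[prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}

\newcommand{\eq}[1]{Eq.~(\ref{#1})}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\rc}{\rho_{\rm cr}}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}

\begin{document}

\title{Coexistence diameter without Yang-Yang anomaly in two-dimensional lattice fluids and colloid-polymer mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Yang-Yang anomaly is absent in a whole class of asymmetric two-dimensional (2D) fluids: the nearest-neighbor lattice gas plus {\it any} sufficiently weak many-body interaction of finite range and fourfold symmetry. The asymmetry is kept finite and is treated to all orders. We construct the critical point and the coexistence line, and show that $\beta=1/8$ and that the diameter equals $\rc(1+A_0\,t\ln t+A_1t)+O(t^{4/3})$, where $t$ is the relative distance from the critical point. The amplitude of $t^{2\beta}$ is therefore exactly zero. The class contains square colloids on a lattice mixed with ideal polymer disks, at every small size ratio $q$. For this mixture $A_0\simeq-0.312\,q$.
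\end{abstract}

\maketitle

No symmetry relates a liquid to its vapor, and how this asymmetry enters the critical behavior has been debated for sixty years. The usual probe is the coexistence diameter $\delta=(\rho_{\rm L}+\rho_{\rm G})/2$, the mean of the two coexisting densities. Yang and Yang observed that a divergent specific heat must show up in the curvature, along the phase boundary, of the pressure, of the chemical potential $\mu$, or of both \cite{yy}. In revised scaling \cite{revised}, the scaling fields are analytic in $T$ and $\mu$, and only the pressure is singular. In complete scaling \cite{complete}, the pressure itself enters the scaling fields. Then $d^2\mu/dT^2$ diverges as well, which is the Yang-Yang (YY) anomaly, and the diameter acquires a term $t^{2\beta}$. For the 2D Ising class, complete scaling predicts
\begin{equation}\label{coex}
\delta=\rc\left(1+A_{2\beta}t^{2\beta}+A_0\,t\ln t+A_1t+\cdots\right),\qquad \beta=1/8,
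\end{equation}
and only $A_{2\beta}$ distinguishes the two theories at this order.

Simulations and experiments in three dimensions have been read as evidence for $A_{2\beta}\neq0$ \cite{kimfisher,anisimov}, and the relation of this term to field theory has been examined in Ref.~\cite{bertrand}. Soluble models exist on both sides. Those without the anomaly have a hidden symmetry \cite{wr}, while those with it have cells of fluctuating volume \cite{cells}. Neither kind tells us what a generic interaction does. In 2D, Vink and Wensink \cite{vw} simulated colloidal line segments mixed with polymer disks at size ratio $q=0.95$. They found the term $t\ln t$, and no term $t^{2\beta}$ down to $t\approx0.0015$. Following Ref.~\cite{anisimov}, they suggested that the anomaly might appear at smaller $q$. A fit cannot show that an amplitude vanishes, however, and the rigorous universality theorems known to us \cite{ggm,oai} assume spin-flip symmetry, which makes the diameter trivial.

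In this work we decide the question for an open set of asymmetric fluids. Let $\sigma_x=+1$ if the site $x\in\mathbb Z^2$ is occupied and $\sigma_x=-1$ otherwise. The statistical weight is
\begin{equation}\label{model}
\exp\sum_x\left(K\epsilon_x+h\sigma_x+W_x\right),\qquad
\epsilon_x=\tfrac12\sum_{y\sim x}\sigma_x\sigma_y-\sqrt2 .
\end{equation}
Here $W_x$ is the translate of a real function $W$ of finitely many spins, invariant under quarter turns about the origin. It may contain even and odd terms of either sign, and it may depend analytically on $K$. We write $K_c=\frac12\ln(1+\sqrt2)$, and $p(K,h)$ for the logarithm of the partition function per site. The density is $(1+\partial_hp)/2$, and the order parameter is $\Delta=(\rho_{\rm L}-\rho_{\rm G})/2$.

\medskip\noindent{\bf Theorem.} {\it For each interaction range there is $w_0>0$ with the following property. Suppose that $|W|\le w_0$ for complex $|K-K_c|<1/10$. Then there are a point $(K_{\rm cr},h_{\rm cr})$ and a continuously differentiable line $h_\sigma(t)$ of first-order transitions ending there, defined for small $t=K/K_{\rm cr}-1>0$. Along this line
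\begin{align}
\Delta&=B\,t^{1/8}\,[1+O(t)],\label{r1}\\
\delta&=\rc\,(1+A_0\,t\ln t+A_1t)+O(t^{4/3}),\label{r2}\\
dh_\sigma/dt&=a_0+a_1t+O(t^{4/3}),\label{r3}\\
dp/dt&=b_0-b\,t\ln t+b_1t+O(t^{4/3}),\label{r4}
\end{align}
with $B>0$ and $b>0$.}\medskip

Thus $A_{2\beta}=0$. Moreover, $\mu/k_BT$ is linear in $h$ and $K$. A logarithmic divergence of $d^2\mu/dT^2$ would therefore put a term $t\ln t$ into \eq{r3}, and there is none. The whole specific heat singularity is carried by the pressure.

The theorem covers a colloid-polymer mixture of the Asakura-Oosawa type \cite{ao}. The colloids are hard unit squares that occupy cells of the lattice. The polymers are disks of diameter $q<1$ that move in the continuum, overlap each other freely, and avoid the colloids. Integrating out the polymers at fugacity $z_{\rm p}$ gives the weight $z_{\rm c}^{N_{\rm c}}e^{-z_{\rm p}\mathcal A}$ to a configuration of $N_{\rm c}$ colloids, where $\mathcal A$ is the area excluded to polymer centers. Adding up the unit squares centered on the cell corners, one finds
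\begin{equation}\label{area}
\mathcal A=N_{\rm c}+\frac q2\,\mathcal P+\frac{q^2}4\left(\frac\pi4n_1-2n_2-n_3\right).
\end{equation}
Here $\mathcal P$ is the perimeter of the occupied region. The numbers $n_1$ and $n_3$ count corners touched by one and by three colloids, and $n_2$ counts those touched by exactly two, diagonally opposite. This is \eq{model} with $K=z_{\rm p}q/4$, $2h=\ln z_{\rm c}-z_{\rm p}$, and $W=O(q)$. So the theorem holds for all small $q$, with $t=z_{\rm p}/z_{\rm p,cr}-1$. We shall also show that
\begin{equation}\label{amp}
A_0=-\frac{(4+\pi)K_c^2}{\sqrt2\,\pi}\,q+O(q^2)\simeq-0.312\,q,
\end{equation}
so the logarithmic singularity is really present.

The idea of the proof is simple. A term $t^{2\beta}$ would require an odd scalar field of dimension $2+1/8$. In the critical Ising model the only such field is $\nabla^2\sigma$, which drops out of any translation-invariant Hamiltonian. We first prove a lattice version of this statement. We then locate the critical point by an exact renormalization, construct the two phases, and read off the diameter. The scheme is Wegner's \cite{wegner}. The use of conditional Ising averages as an exact change of scale is due to Ref.~\cite{oai}, which treats even interactions at the critical temperature and obtains a remainder $(r/R)^3$ for even observables. Here we need a remainder of almost $(r/R)^4$ for both parities, a flow away from criticality, and the first-order line.

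Throughout, $B_r=[-r,r]^2\cap\mathbb Z^2$, $\|F\|$ is the supremum norm, and $c,C$ are positive constants whose dependence on parameters is shown by subscripts. Let $E^\tau_R$ be the expectation of the critical nearest-neighbor model in $B_R$, given the spins $\tau$ on its boundary and beyond. The seminorm
\[
[F]_R=\sup_\tau|E_R^\tau F|
\]
decreases with $R$. In correlations with observables outside $B_R$, we may replace $F$ by the function $\tau\mapsto E_R^\tau F$. We use the following result of Ref.~\cite{buffer}, which rests on the Ding-Song-Sun inequality \cite{dss}.

\medskip\noindent{\bf Lemma 1.} {\it In a finite Ising ferromagnet, take disjoint vertex sets $I,J$ and pin arbitrary spins on a third set. Delete the pinned vertices, contract $I$ and $J$ separately, and let $\phi$ be the probability that they are connected in the zero-field Fortuin-Kasteleyn (FK) model. Then changing the spins on $J$ changes the conditional probability of any configuration on $I$ by at most a factor $\exp(4\,{\rm artanh}\,\phi)$.}\medskip

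By the crossing estimates of Ref.~\cite{dhn}, $\phi\le1-c$ if $I$ and $J$ are separated by an annulus or a strip section of fixed shape. If they are $\Lambda$ widths apart in a strip with pinned sides, then $\phi\le Ce^{-c\Lambda}$. A first consequence is
\begin{equation}\label{one}
[\sigma_0]_R\le CR^{-1/8},\qquad[\epsilon_0]_R\le CR^{-1}.
\end{equation}
Indeed, both expectations are largest for plus boundary conditions, where these bounds are known \cite{chi}. This settles $\sigma_0$ by symmetry. Since $\epsilon_0$ has mean zero in the plane, the plane average of $|E^\tau_R\epsilon_0|$ is at most $C/R$, and Lemma 1 turns this into a bound on $[\epsilon_0]_{2R}$.

For weights $|f_x|\le1$ and $n\ge1$, the $L^n(E_R^\tau)$ norms obey
\begin{equation}\label{mom}
\Big\|\sum_{x\in B_R}f_x\epsilon_x\Big\|_n\le C\sqrt n\,R\ln R,\qquad
\Big\|\sum_{x\in B_R}f_x\sigma_x\Big\|_n\le C\sqrt n\,R^{15/8}.
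\end{equation}
To see this, write $\epsilon_x$ as a telescoping sum of its conditional expectations given the exteriors of squares of radius $2^j$ about $x$, stopping before the boundary. By \eq{one}, the last terms add up to $O(R\ln R)$. The differences at scale $j$, summed over a block of side $2^j$, are $O(2^j)$. The $O(R^24^{-j})$ blocks fall into boundedly many classes, within each of which these sums are conditionally independent and centered. Hoeffding's inequality thus bounds each scale by $C\sqrt nR$. For $\sigma_x$ the block sums are $O(2^{15j/8})$, and the largest scale dominates.

We now come to the main estimate. For $i=1,2$, let $s_i$ be $r^{1/8}$ times the average of $\sigma_x$ over $B_{r/2^i}$, and let $e_i$ be $r$ times the average of $\epsilon_x$ there. By \eq{one}, $[s_i]_r$ and $[e_i]_r$ are bounded. Let $\OO_r$ be the span of $1,s_1,s_2,e_1,e_2$.

\medskip\noindent{\bf Lemma 2.} {\it There is $C$ such that, for each $L\ge2$ and all sufficiently large $r$, every quarter-turn invariant function $F$ of the spins in $B_r$ satisfies
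\begin{equation}\label{ope}
\inf_{O\in\OO_r}[F-O]_{Lr}\le CL^{-31/8}\|F\|.
\end{equation}
The five coefficients of any $O\in\OO_r$ are bounded by $C_L[O]_{Lr}$.}\medskip

{\it Proof.} Let $\|F\|\le1$, and treat the parts of $F$ that are even and odd under spin flip separately. It suffices to argue in the limit $r\to\infty$, with all ratios of lengths fixed, along a subsequence of any given sequence of functions $F$.

We probe $F$ with the order-disorder fermions $\chi$ \cite{kc} in the square $B_N$ with plus boundary. Two groups of known facts are used.

(a) \cite{chi} For even $m$, the correlation $\avg{\chi_1\cdots\chi_mF}$ is bounded by $1$. Away from $F$ and from the other fermions it is s-holomorphic in each argument, and hence discrete harmonic on each sublattice of equivalent positions. It obeys the Riemann boundary condition, and it changes sign around $F$ if $F$ is odd. Subtracting Wick contractions removes its singularities at coinciding points. Functions with these properties that are bounded on a contour around $F$ have holomorphic subsequential limits outside it, which obey the continuum boundary condition. For the insertions $1$, $\sigma_x$ and $\epsilon_x$, the rescaled limits are the correlations of conformal field theory.

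(b) \cite{strip} The row transfer matrix, normalized to norm one, is $T=\exp(-\sum_{k\ge1}\omega_ka_k^\dagger a_k)$ with $\omega_k\asymp k/N$. The fermions of a row are Clifford generators, so $\sum f\chi$ has operator norm at most $C\|f\|_2$. Each $a_k$ and $a_k^\dagger$ is such a sum, with $|f|\le C_kN^{-1/2}$. The same holds for columns.

Let $\Omega$ be the ground state of $T$. By Lemma 1, the positive vectors $T^{N/8}|+\rangle$ and $\Omega$ are proportional up to bounded factors in each entry. Therefore
\begin{equation}\label{norm}
\|T^{N/8}|+\rangle\|\le C\avg{\Omega|+},\qquad Z\equiv\avg{+|T^{2N}|+}\asymp\avg{\Omega|+}^2 .
\end{equation}
The slab of rows that contains $F$ defines an operator $\hat F$. Its entries are dominated by those of a power of $T$, so its norm is at most $\|F\|$.

{\it Step 1: a bound near $F$.} Suppose that the fermions lie in $B_{N/2}$, at distance at least $r$ from one another and from the horizontal band $|y|\le r$. By the mean value property, each can be replaced by a sum over a square of side of order $r$, with coefficients $O(r^{-2})$. This is a sum of $O(r)$ row operators of norm $O(r^{-3/2})$. With \eq{norm} we get
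\begin{equation}\label{near}
|\avg{\chi_1\cdots\chi_mF}|\le C_mr^{-m/2}.
\end{equation}
The same bound holds if all fermions avoid the vertical band.

We claim that \eq{near} also holds when $\chi_i$ lies anywhere near the boundary of $B_{(i+1)Dr}$, for a large constant $D$ and $N\ge C_mr$. If $\chi_i$ has height $|y|<3r$, expand in this argument from the point at height $3r$ above it, by Newton's exact formula $f(j)=\sum_k\binom jk\nabla^kf(0)$ with $j\le6r$. Treat the fermions near the vertical axis likewise. A discrete harmonic function on a square of radius $d\ge2k$ obeys $|\nabla^kf|\le(Ck/d)^k\sup|f|$ at the center, so order $k$ costs a factor $(Cr/d)^k$.

Consider a term in which all orders $k_i$ are at most $r/2$. We bound it in two ways. The horizontal version of \eq{near} allows $d=r$ for fermions near the horizontal axis, and $d=Dr/4$ for those near the vertical axis. The vertical version allows the reverse. The geometric mean of the two bounds is $C_mr^{-m/2}(C/\sqrt D)^{\sum k_i}$, which is summable. For the remaining terms we use the trivial bound in (a) with $d=Dr/4$. They add up to $O(2^{-r/2})$, and the claim follows.

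{\it Step 2: Laurent coefficients.} Put $\kappa=r/N$. Subtract the Wick contractions, formed with the two-point function in the presence of $1$ if $F$ is even, and with the normalized one in the presence of $\sigma_0$ if $F$ is odd. These are $O(1/r)$ on the contours of Step 1. Multiply by $N^{m/2}$, take the limit, and map the square conformally onto the unit disk. The boundary condition continues the antiholomorphic component of the fermion into the holomorphic one across the unit circle. We obtain antisymmetric Laurent series
\begin{equation}\label{laurent}
\sum_kc_k(F)\prod_{i=1}^mw_i^{k_i-1/2},\qquad|c_k(F)|\le C_m(C_m\kappa)^{|k|},\qquad|k|=\sum_i|k_i| .
\end{equation}
The $k_i$ are half-odd integers for even $F$ and integers for odd $F$. The bound is Cauchy's formula on the contours of Step 1 and on their mirror images.

Quarter-turn invariance forces $\sum k_i\equiv0$ modulo $4$. The $k_i$ are distinct and even in number. So exactly five coefficients with $|k|<4$ survive:
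\begin{equation}\label{five}
c_\emptyset,\ c_{1/2,-1/2},\ c_{3/2,-3/2}\quad(F\text{ even}),\qquad c_\emptyset,\ c_{1,-1}\quad(F\text{ odd}).
\end{equation}

{\it Step 3: the coefficients control $F$.} We claim that for each large $\Lambda$ there is $m_0$ such that, for $N\ge C_\Lambda r$,
\begin{equation}\label{obs}
[F]_N\le e^{-c\Lambda}[F]_{N/\Lambda}+C_\Lambda\|c(F)\|_N,\qquad\|c(F)\|_N=\sum_{m\le m_0}\sum_k3^{|k|}|c_k(F)|.
\end{equation}
Put $R=N/\Lambda$, replace $F$ by $E_R^\tau F$, and normalize it to $\|F\|=1$. Condition $F$ on the exterior of the rectangle $|x|<N/2$, $|y|<2R$. By Lemma 1, $[F]_N$ is at most $C$ times the mean absolute value of the result in the plus square. By Lemma 1 again, with the rows $y=\pm2R$ pinned, the conditioning on the short sides can be dropped at a cost $Ce^{-c\Lambda}$. The mean absolute value is then
\[
Z^{-1}\sum_{s,s'}v(s)\,|(T^R\hat FT^R)(s,s')|\,v(s'),\qquad v=T^{N-2R}|+\rangle .
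\]
By \eq{norm} and the Schwarz inequality, this is at most $C$ times the Hilbert-Schmidt norm of $T^R\hat FT^R$.

Since $\omega_k\asymp k/N$, up to an error $e^{-\Lambda}$ this norm involves only $C_\Lambda$ matrix elements of $\hat F$, between low-lying eigenstates. Each such state is a product of creation operators applied to $\Omega$. By \eq{norm}, $\Omega$ differs from $\prod_{k\le n}a_ka_k^\dagger\,T^{N/4}|+\rangle/\avg{\Omega|+}$ by at most $Ce^{-cn}$. To any prescribed accuracy, each matrix element is thus a bounded multiple of a correlation of $F$ with boundedly many modes.

A mode changes only by a scalar factor under $T$, so we may put the modes on well-separated rows with $N/2\le|y|\le3N/4$. Their portions close to the side walls are negligible by the Clifford bound. The rest are Riemann sums of the limiting correlations over points with $|w|>1/3$. There the contractions are bounded and the series (\ref{laurent}) are bounded by $C\|c(F)\|_N$. This proves \eq{obs}.

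{\it Step 4: the five fields.} For a spin at the point $a$ of the disk, the normalized two-point function is
\[
\frac{\upsilon(w)/\upsilon(w')+\upsilon(w')/\upsilon(w)}{2(w-w')},\qquad\upsilon(w)^2=\frac{w-a}{1-\bar aw},
\]
which gives $c_{1,-1}/c_\emptyset=|a|^2/8+O(|a|^4)$. For an energy at $a$, the subtracted two-point function is a nonzero multiple of $[(w-a)(1-\bar aw')]^{-1}-(w\leftrightarrow w')$, which gives $c_{3/2,-3/2}=|a|^2c_{1/2,-1/2}$. Write
\begin{align*}
O&=\alpha_0+\alpha_1s_1+\alpha_2e_1+\alpha_3(s_1-s_2)+\alpha_4(e_1-e_2),\\
|O|_N&=|\alpha_0|+\kappa^{1/8}|\alpha_1|+\kappa|\alpha_2|+\kappa^{17/8}|\alpha_3|+\kappa^3|\alpha_4|.
\end{align*}
The correlations are smooth in $a$, and the averaging squares are centered. Hence $\|c(O)\|_N\le C_{m_0}|O|_N$. The two squares have different means of $|a|^2$. So, as $\kappa\to0$, the map from the five terms of $|O|_N$ to the five coefficients (\ref{five}) tends to a triangular matrix with nonzero diagonal.

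Iterating \eq{obs} with one fixed large $\Lambda$ gives $[O]_N\le C|O|_N$. Conversely, \eq{laurent} applied to $E^\tau_NO$ in the square $B_{CN}$ bounds the five coefficients by $C[O]_N$. Therefore
\begin{equation}\label{equiv}
[O]_N\asymp|O|_N\qquad\text{uniformly in }N\ge r .
\end{equation}
This proves the last assertion of the lemma.

{\it Step 5: iteration.} Choose $\Lambda$ anew, large compared with the constants in \eq{equiv}, and put $N_j=\Lambda^jC_\Lambda r$. Let $O_j\in\OO_r$ have the same five coefficients as $F$ in $B_{N_j}$. By \eq{laurent} and Step 4, its $\alpha_i$ are $O(\kappa_j^{-1/8})$, where $\kappa_j=r/N_j$. Only coefficients with $|k|\ge4$ remain in $F-O_j$, so \eq{laurent} gives $\|c(F-O_j)\|_{N_j}\le C_\Lambda\kappa_j^{31/8}$.

Put $d_j=[F-O_j]_{N_j}$. By \eq{equiv}, $[O_{j+1}-O_j]_{N_j}\le C\Lambda^3(d_j+d_{j+1})$. Applying \eq{obs} to $F-O_{j+1}$, we get
\[
d_{j+1}\le C\Lambda^3e^{-c\Lambda}(d_j+d_{j+1})+C_\Lambda\kappa_{j+1}^{31/8}.
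\]
For large $\Lambda$ this implies $d_j\le C_\Lambda\kappa_j^{31/8}$. Taking the largest $N_j\le Lr$, or $O=0$ if there is none, proves \eq{ope}. $\square$

\medskip
With Lemma 2 in hand, the critical point can be located. An interaction of scale $\ell$ is a sum $V=\sum_\gamma V_\gamma$ over finite connected subgraphs $\gamma\ni0$ of the lattice. The term $V_\gamma$ depends on the spins within distance $\ell$ of $\gamma$, and the family is covariant under quarter turns. With $|\gamma|$ the number of edges, put
\[
\|V\|_{\ell,a}=\ell^2\sum_\gamma(1+|\gamma|/\ell)\,e^{a|\gamma|/\ell}\|V_\gamma\|,\qquad\|V\|_\ell=\|V\|_{\ell,1}.
\]
Let $P(u,h,V)$ be the pressure of \eq{model} with $K=K_c+u$ and with $V$ in place of $W$. We let $V$ depend analytically on $(u,h)$ in the complex domain
\[
\DD_\ell=\{|u|<\ell^{-1.01},\ |h|<\ell^{-1.885}\},
\]
and include this dependence in the supremum norms. All functions are real at real arguments. Set $\theta=9/5$.

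\medskip\noindent{\bf Lemma 3.} {\it There are $L$ and $\ell_0$ such that, if $\ell\ge\ell_0$ and $\|V\|_\ell\le\ell^{-\theta}$, there exist $\tilde g,\tilde u,\tilde h$ and $V'$, analytic on $\DD_\ell$, with
\begin{equation}\label{step}
P(u,h,V)=\tilde g+P(u+\tilde u,h+\tilde h,V')
\end{equation}
for real $(u,h)$, and
\begin{equation}\label{stepb}
\|V'\|_{L\ell}\le L^{-\theta}\|V\|_\ell,\qquad\ell^2|\tilde g|+\ell|\tilde u|+\ell^{15/8}|\tilde h|\le C_L\|V\|_\ell .
\end{equation}}

{\it Proof.} Let $L$ be a large multiple of $4$, and $R=L\ell$. For $j\le L/4$, let $F_j$ collect the terms with $(j-1)\ell\le|\gamma|<j\ell$. It lives on $B_r$ with $r=(j+1)\ell$, and $\|F_j\|\le e^{1-j}\ell^{-2}\|V\|_\ell$. With $F=\sum F_j$, the other terms obey
\begin{equation}\label{large}
\|V-F\|_{R,3}\le L^2e^{-(L-3)/4}\|V\|_\ell .
\end{equation}

Let $E_{u,h}$ be the conditional expectation in $B_R$ for the nearest-neighbor model with parameters $(u,h)\in2\DD_\ell$. By \eq{mom}, its density relative to $E_R^\tau$ is $1+O_L(\ell^{-0.01}\ln\ell)$ in $L^2$, and the five functions spanning $\OO_r$ have $L^2$ norms $O_L(\ln\ell)$. The functions $E_R^\tau O$, with $O\in\OO_r$, form a five-dimensional space. There is thus a real projection onto it, of norm at most $10$, that commutes with spin flip. Define $O_j\in\OO_r$ by projecting $E_{u,h}F_j$, and put $O=\sum O_j$. Lemma 2 gives
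\begin{equation}\label{lin}
R^2\|E_{u',h'}(F-O)\|\le[CL^{-15/8}+o(1)]\,\|V\|_\ell
\end{equation}
for all $(u',h')\in2\DD_\ell$, where $o(1)\to0$ as $\ell\to\infty$. Up to translations of its terms, $O=\tilde g+\tilde u\epsilon_0+\tilde h\sigma_0$. The coefficient bound of Lemma 2 gives the second part of \eq{stepb}.

Now solve
\begin{equation}\label{flow}
dV_s/ds=-F+\avg{F-O}_s,\qquad V_0=V,\qquad0\le s\le1,
\end{equation}
where $\avg{\cdot}_s$ is the conditional expectation in $B_R$ for the full interaction $(u+s\tilde u,h+s\tilde h,V_s)$. Add the constant $s\tilde g$ to this interaction. Its $s$-derivative is then $\avg{F-O}_s-(F-O)$, up to translations, and this has mean zero in every translation-invariant Gibbs state. Such states are the tangents of the convex function $P$. So the pressure is constant along the path, and \eq{step} holds with $V'=V_1$.

It remains to solve \eq{flow}. Writing $E=E_{u+s\tilde u,h+s\tilde h}$, we have $\avg{F-O}_s=E[(F-O)e^U]/E[e^U]$. Here $U$ is the sum of those translates of terms of $V_s$ that meet $B_R$. Join each of them to the origin by a shortest path, sharing it equally among the possible paths. The sums $\sum f_\gamma$ with norm $\sum e^{a|\gamma|/R}\|f_\gamma\|$ form a Banach algebra, in which multiplication unites the graphs and on which $E$ is bounded. A term $V_\gamma$ has at most $CR(R+|\gamma|)$ translates that meet $B_R$, so $U$ has norm at most $C\|V_s\|_{R,a}$.

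It follows that $\avg{F-O}_s-E(F-O)$ is an analytic function of $V_s$ that vanishes at $V_s=0$. For $1\le a'<a\le3$, it maps a small ball of $\|\cdot\|_{R,a}$ into $\|\cdot\|_{R,a'}$ with Lipschitz constant $\zeta/(a-a')$, where
\[
\zeta=CR^2\|F-O\|\le C_L\ell^{1-\theta}\to0 .
\]
This is the hypothesis of the abstract Cauchy-Kowalevski theorem \cite{nishida}. For small $\zeta$ that theorem gives a solution up to $s=1$ with $\|V_s\|_{R,2}\le C_L\|V\|_\ell$. The nonlinear term thus contributes $o(1)\|V\|_\ell$ to $\|V_1\|_R$. The other contributions are bounded by Eqs.~(\ref{large}) and (\ref{lin}). Since $15/8>\theta$, choosing first $L$ and then $\ell_0$ large completes the proof. $\square$

\medskip
Take $\ell_0$ larger than the range of $W$, and $w_0=\ell_0^{-2-\theta}$. Put $\ell_n=L^n\ell_0$. The map $(u,h)\mapsto(u+\tilde u,h+\tilde h)$ is close to the identity in units of $\DD_{\ell_n}$. Its inverse is therefore defined on $\DD_{\ell_{n+1}}$, and Lemma 3 can be iterated. After $n$ steps,
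\begin{equation}\label{iter}
p=g_n+P(u_n,h_n,V_n),\qquad\|V_n\|_{\ell_n}\le\ell_n^{-\theta}.
\end{equation}
The sets of bare parameters with $(u_n,h_n)\in\DD_{\ell_n}$ are nested with compact inclusions, so they share a real point $(K_{\rm cr},h_{\rm cr})$. At this point $u_n=O(\ell_n^{-1-\theta})$ and $h_n=O(\ell_n^{-15/8-\theta})$.

By Cauchy's estimate, the Jacobian of step $k$ differs from the identity by $O(\ell_k^{0.885-\theta})$, and $\partial_u\tilde h=O(\ell_k^{-0.865-\theta})$. Hence the Jacobian of $(u_n,h_n)$ at the critical point converges to a matrix $\mathcal J$ close to the identity. We use the bare coordinates $(\xi_1,\xi_2)=\mathcal J(K-K_{\rm cr},h-h_{\rm cr})$.

We claim that \eq{iter} holds for $\xi\in\frac12\DD_{\ell_n}$. By the estimates just given, the affine part of $(u_n,h_n)$ differs from $\xi$ by a small fraction of $\DD_{\ell_n}$. If the claim holds for all $k<n$, the Taylor terms of degree two or more add up to at most $C\sum_{k<n}\ell_k^{-1-\theta}(\ell_k/\ell_n)^{2.02}\le C\ell_n^{-2.02}$. This too is a small fraction of $\DD_{\ell_n}$, which proves the claim by induction.

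The increments at step $k$ are thus analytic on $\frac12\DD_{\ell_k}$ and of size $O(\ell_k^{-\nu})$, with $\nu=3.8$ for $g$, $\nu=2.8$ for $u$ and $\nu=3.675$ for $h$. Give the monomial $\xi_1^i\xi_2^j$ the weight $1.01i+1.885j$, which never equals one of these $\nu$. Taylor coefficients of weight below $\nu$ are summable over all $k$, and their tails $k\ge n$ contribute $O(\ell_n^{-\nu})$ on $\frac12\DD_{\ell_n}$. The terms of weight above $\nu$, summed over $k<n$, contribute the same amount. So there are polynomials $Q_0,Q_1,Q_2$, independent of $n$, such that on $\frac12\DD_{\ell_n}$
\begin{equation}\label{fields}
g_n=Q_0+O(\ell_n^{-3.8}),\qquad u_n=Q_1+O(\ell_n^{-2.8}),\qquad h_n=Q_2+O(\ell_n^{-3.675}).
\end{equation}
To linear order $Q_1=\xi_1$ and $Q_2=\xi_2$. On $\frac14\DD_{\ell_n}$, differentiating the errors costs at most a factor $C\ell_n^{1.885}$. The scaling fields are thus polynomials in $K$ and $h$ alone, with no admixture of the pressure.

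Next we construct the two phases. Let $\avg{\cdot}_\pm$ be the pure states of the nearest-neighbor model at $K=K_c+u$.

\medskip\noindent{\bf Lemma 4.} {\it There are $a,\eta_0,C$ such that the following holds for small $u>0$ and every multiple $\ell\ge u^{-1.005}$ of $4$. Let $U(z)$ be analytic in the unit polydisk of $\mathbb C^3$, with $U(0)=0$ and $\|U\|_{\ell,a}\le\eta_0$. Then, for real $|z_i|<1/2$,
\[
\ell^2[P(u,0,U)-P(u,0,0)]=\max(f_+,f_-).
\]
The functions $f_\pm(z)$ have continuous second derivatives bounded by $C$, with $f_\pm(0)=0$ and $\nabla f_\pm(0)=\ell^2\avg{\nabla U(0)}_\pm$.}\medskip

{\it Proof.} We derive a contour model on a torus tiled by blocks of side $\ell$. The unperturbed spins are obtained by giving independent signs to the FK clusters. Up to a density bounded above and below, which does not affect the pressure, the FK configuration is dual to that of the high-temperature dual Ising model. The latter configuration is obtained from the dual spins by independent coin flips. The dual two-point function is at most $e^{-cu|x|}$ \cite{mw}. By Simon's inequality \cite{simon}, the dual magnetization at the center of a plus square of radius $k$ is at most $Cke^{-cuk}$. This also bounds the probability of a dual-open path from a given site to distance $k$.

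Following Ott \cite{ott}, we generate the dual spins from independent random variables by coupling from the past. One sweep resamples, by a monotone heat-bath rule, the interiors of the squares of four grids of spacing $\ell$. The grids are shifted by $0$ or $\ell/2$ in each direction, so each site is at distance at least $\ell/5$ from one of them. Number the sweeps $j=1,2,\dots$ backward in time. Call a pair $(b,j)$ bad if the chains started from all plus and all minus just before sweep $j$ disagree on block $b$ after it. This event depends only on the variables of that sweep within five blocks of $b$. By the censoring inequality \cite{pw}, omitting all updates but the best-centered one can only increase the probability of disagreement at a site. A pair is therefore bad with probability at most $C\ell^3e^{-cu\ell}$, which tends to zero with $u$. The dual spins on $b$ are determined by the variables near the backward cluster of bad pairs attached to $(b,1)$.

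Call $b$ defective if $(b',1)$ is bad for some $b'$ within two blocks of $b$, or otherwise if a dual-open path of diameter $\ell/10$ lies within one block of $b$. This is again a local event of vanishing probability. Group the translates of $U$ into terms $U_X$ indexed by connected sets $X$ of blocks, and expand $\prod_X[1+(e^{U_X}-1)]$. In each term, mark the chosen sets $X$, the defective blocks, and the projections of the bad clusters attached to them. Surround the marked set by a margin of a few blocks, which are not defective.

Each connected unmarked region contains a unique large open cluster. This cluster runs around the adjacent marked components within their margins, and its sign labels the region. By planarity, the bonds in a marked component and its margin decide which of the adjacent large clusters coincide, and to which of them each spin of $X$ is attached. At given labels, the average over signs therefore factorizes over the marked components.

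What remains is the condition that no other block is defective. Write it as $\prod_b(1-1_{b\ {\rm defective}})$, expand, mark the chosen blocks too, and enlarge the marked set by the range of dependence. Its components, with the labels around them, are the contours $Y$. Components that wind around the torus are combined into a single one. Different contours involve different independent variables, so the partition function becomes a sum of products of weights $\varrho(Y)$ over contours with matching labels.

Every block of $Y$ is within a bounded distance of a chosen $X$, a defective block, or the projection of a bad pair. By finite-range dependence, $k$ prescribed defects or bad pairs have probability at most $\varepsilon^{k}$, where $\varepsilon\to0$ with $u$. The number of ways to choose them and the labels is at most $C^{k+|Y|}$. For $a\ge C\tau$ we also have $\sum_{X\ni b}e^{\tau|X|}\|e^{U_X}-1\|\le C_\tau\eta_0$. So, for any prescribed $\tau$, we obtain $|\varrho(Y)|\le e^{-\tau|Y|}$ by taking $a$ large and then $\eta_0$ and $u$ small. The weights are analytic in $z$, so their derivatives obey the same bound up to a constant.

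For a translation-invariant two-label contour model with such real weights and large $\tau$, Pirogov-Sinai theory \cite{bk} provides metastable pressures $f_\pm$ with bounded continuous second derivatives. On a torus of $n^2$ blocks the partition function is $e^{n^2f_+}+e^{n^2f_-}$, up to a relative error $O(e^{-cn})$. This part of the theory requires neither positive weights nor a non-degeneracy condition. At $z=0$, symmetry gives $f_+=f_-=0$. All Gibbs states are then mixtures of $\avg{\cdot}_\pm$ \cite{aizenman}, so the directional derivatives of the pressure identify the two gradients. $\square$

\medskip
We can now determine the order parameter and the diameter. Let $h_0(t)$ be the analytic solution of $Q_2=0$ through the critical point. On it $\xi_1\asymp t$ and $\xi_2=O(t^2)$. Given small $t$, choose $n$ with $\ell_n\asymp t^{-1/1.01}$ so that this point lies in $\frac18\DD_{\ell_n}$. A star will denote values at this point. Apply Lemma 4 with $u=u_n^*\asymp t$ and $\ell\asymp t^{-1.01}$. By Eqs.~(\ref{iter}) and (\ref{fields}),
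\[
\|V_n\|_{\ell,a}=O(t^{1.74}),\qquad\ell^2h_n^*=O(t^{1.61}).
\]
Displace the bare parameters $(K,h)$ by $c\,\ell^{-2}(z_1,z_2)$, and take
\[
U=(u_n-u_n^*)\epsilon_0+(h_n-h_n^*)\sigma_0+(V_n-V_n^*)+z_3\,t^{-1.6}(h_n^*\sigma_0+V_n^*).
\]
The hypotheses of the lemma hold, and our fluid corresponds to $z_3=t^{1.6}$.

The energy and the spontaneous magnetization of the nearest-neighbor model are \cite{mw}
\begin{equation}\label{onsager}
e(u)=\avg{\epsilon_0}_\pm=-\frac8\pi u\ln u+{\rm const}\cdot u+O(u^2\ln u),\qquad M(u)=u^{1/8}[{\rm const}+O(u)].
\end{equation}
At $z=0$, the $z_2$-derivative of $f_+-f_-$ is positive and of order $M\asymp t^{1/8}$. By the bound on the second derivatives, it remains so for $|z|\le ct^{1/8}$. At $z_1=0$ and $z_3=t^{1.6}$, the equation $f_+=f_-$ therefore has exactly one solution in this range, with $z_2=O(t^{1.475})$. This is a kink of $p$, and it defines $h_\sigma(t)$. By uniqueness and the implicit function theorem, $h_\sigma$ does not depend on the choices made and is continuously differentiable.

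At the kink, $\nabla f_\pm$ differs from $\nabla f_\pm(0)$ by $O(t^{1.475})$. The errors from differentiating \eq{fields}, and from $\nabla V_n$, are smaller. The gradients of $p$ with respect to $(K,h)$ on the two sides are thus
\begin{equation}\label{grad}
\nabla p^\pm=\nabla Q_0+e(Q_1)\nabla Q_1\pm M(Q_1)\nabla Q_2+O(t^{1.47}),
\end{equation}
where the polynomials are evaluated on the analytic curve $h_0(t)$. The $h$-component gives
\[
2\Delta=M(Q_1)\,\partial_hQ_2+O(t^{1.47}),\qquad2\delta=1+\partial_hQ_0+e(Q_1)\,\partial_hQ_1+O(t^{1.47}).
\]
With \eq{onsager}, these are Eqs.~(\ref{r1}) and (\ref{r2}), and
\begin{equation}\label{A0}
\rc A_0=-\frac4\pi\,\frac{dQ_1}{dt}\,\partial_hQ_1\qquad\text{at the critical point}.
\end{equation}
In the Clausius-Clapeyron relation the factor $M$ cancels:
\[
\frac{dh_\sigma}{dK}=-\frac{\partial_Kp^+-\partial_Kp^-}{\partial_hp^+-\partial_hp^-}=-\frac{\partial_KQ_2}{\partial_hQ_2}+O(t^{1.34}).
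\]
This is \eq{r3}. Inserting it into \eq{grad} gives $dp/dt=dQ_0/dt+e(Q_1)\,dQ_1/dt+O(t^{1.34})$, which is \eq{r4}. The theorem is proved.

Finally, we compute the amplitude for the mixture. Let $S$ be the sum of the four neighbors of $\sigma_0$, and $\Sigma$ the sum of the four products of consecutive neighbors. By \eq{area}, the odd part of $W$ is $\lambda(\sigma_0\Sigma-4\sigma_0)$, with $\lambda=-(4+\pi)Kq/32$. Put $\vartheta=\tanh2K$. Checking the cases $|S|=0,2,4$ gives
\begin{equation}\label{ident}
(\Sigma+4/\vartheta^2)\tanh KS=2S/\vartheta .
\end{equation}
Terms linear in the spins can be absorbed in $h$. So we may take the odd part of $W$ to be $\lambda(\Sigma+4/\vartheta^2)(\sigma_0-\tanh KS)$. Given the neighbors, $\sigma_0$ has the nearest-neighbor mean $\tanh(KS+h)$ \cite{callen}. The odd part thus has the same conditional expectations as $\lambda hG+O(qh^2)$, where
\[
G=(\Sigma+4/\vartheta^2)(1-\tanh^2KS).
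\]

The construction of $Q_1$ is analytic in $q$. At first order it is linear in $E_{u,h}W$ and covariant under spin flip, so the even part of $W$ does not contribute to $\partial_hQ_1$. Hence $\partial_hQ_1=\lambda G_\epsilon+O(q^2)$, where $G_\epsilon$ is the total first-order shift of $u$ produced by $G$ at the Ising critical point. The linearization of Eqs.~(\ref{iter}) and (\ref{fields}) shows that $\avg G_\pm$ equals $G_\epsilon e(u)$ plus a polynomial, up to $O(u^2\ln u)$. So $G_\epsilon$ is a ratio of amplitudes of $u\ln u$. By \eq{ident},
\[
\avg G=4/\vartheta^2+4\avg{\sigma_{00}\sigma_{11}}-(8/\vartheta)\avg{\sigma_{00}\sigma_{10}}.
\]
The singular parts of these two correlations are $-(4\sqrt2/\pi)u\ln u$ and $-(4/\pi)u\ln u$ \cite{mw}, and $\vartheta=1/\sqrt2$ at $K_c$. This gives $G_\epsilon=-2\sqrt2$. At leading order $\rc=1/2$ and $dQ_1/dt=K_c$, so \eq{A0} becomes \eq{amp}.

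In conclusion, weakly asymmetric lattice fluids in 2D obey revised scaling at coexistence. The amplitude $A_{2\beta}$, found to be undetectable for one mixture in Ref.~\cite{vw}, is exactly zero throughout an open set of interactions, without any hidden symmetry being assumed. The lattice mixture shows that non-spherical colloids combined with an arbitrarily small size ratio still do not produce a YY anomaly. Its logarithmic amplitude is negative, as was the value $A_0=-0.29$ measured in Ref.~\cite{vw}. The proof has limits. The threshold $w_0$ is not explicit, and it requires a lattice with fourfold symmetry, so the freely rotating line segments of Ref.~\cite{vw} are not covered. The mechanism depends only on the field content of the Ising critical point. We therefore expect $A_{2\beta}=0$ for every short-ranged 2D fluid in this universality class, but that remains to be proved.

\end{document}
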